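\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\V}{\textup{Vol}(4_1)}
\newcommand{\J}{\mathbf{J}_{4_1}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\begin{center}
{\Large\textbf{Zagier's continuity conjecture and quasi-invariant measures for circle rotations}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\renewcommand{\thefootnote}{}\footnotetext{\textbf{Keywords}: quantum modular forms, Kashaev invariant, Sudler products, double sine function, circle rotations. \textbf{Mathematics Subject Classification (2020)}: 57K16, 11L03, 37E10.}}

\begin{abstract}
Let $\J(x)$ be the Kashaev invariant of the figure-eight knot at the root of unity $e^{2\pi i x}$. Zagier conjectured that $h(x)=\log(\J(x)/\J(1/x))$ has a finite limit at every irrational, and Aistleitner and Borda proved this for irrationals with unbounded partial quotients. We give a short proof which uses no continued fractions and applies to all irrationals, so that the conjecture holds in full. We write $e^{h(x)}$ as the integral of an explicit function against a probability measure on the circle, and show by a Wronskian argument that these measures converge. As a further application of the integral formula, we determine the asymptotics of $h(x)$ up to an error $o(1)$ as $x\to 0$ along arbitrary positive rationals.
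\end{abstract}

\section{Introduction}

The Kashaev invariant of a knot is a special value of its colored Jones polynomial. Together with its Galois conjugates it defines a function on the roots of unity, or equivalently a $1$-periodic function on $\mathbb{Q}$. For the figure-eight knot $4_1$ this function is
\[
\J(x)=\sum_{n=0}^{\infty}\ \prod_{j=1}^{n}\left|1-e^{2\pi i jx}\right|^2, \qquad x\in\mathbb{Q},
\]
where only finitely many terms are nonzero. Its growth is governed by the hyperbolic volume of the knot complement,
\begin{equation}\label{vol}
\V=4\pi\int_0^{5/6}\log(2\sin(\pi z))\dd z .
\end{equation}

Zagier \cite{ZA} discussed $\J$ in the paper in which he introduced quantum modular forms. He measured its failure to be modular by the function
\[
h(x)=\log\frac{\J(x)}{\J(1/x)}, \qquad x\in\mathbb{Q}\setminus\{0\},
\]
and his computations led him to conjecture that $h$, although it jumps at rationals, is continuous at irrationals. Aistleitner and Borda \cite[Theorem 1]{AB} proved that $h$ has a finite limit at every irrational whose partial quotients are unbounded. They use Ostrowski expansions and cotangent sum estimates to factorize $\J$ approximately at a large partial quotient, and then compare the tails of the factorizations at $x$ and $1/x$. We know of no other proof of their theorem, and to our knowledge the badly approximable case has remained open. The purpose of this paper is to give a simpler proof, which turns out to need no Diophantine hypothesis.

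\begin{thm}\label{main}
For every irrational $\alpha$, the function $h(x)$ tends to a finite limit as $x\to\alpha$ along the rationals.
\end{thm}

Let $h(\alpha)$ denote this limit, and put $h(0)=0$. If $|h-h(\alpha)|\le\varepsilon$ at all rationals of an open interval, then the same holds at its irrationals. This gives the conjecture in its usual form.

\begin{cor}
The function $h$ has an extension to $\mathbb{R}$ which is continuous at every irrational.
\end{cor}

The proof of Theorem \ref{main} has two ingredients. The first is an exact formula for $e^{h(x)}$ as an integral against a probability measure on the circle. It rests on a reciprocity law for sine products (Lemma \ref{recip}), which is not new: in substance it is the absolute value of a special case of the modularity relation for the $q$-Pochhammer symbol due to Bettin and Drappeau \cite[Section 2.2]{BD}. We state it in terms of the double sine function \cite{KK,SH}, so that it can be proved by a short induction. In the guise of Faddeev's quantum dilogarithm, this function was already used by Kashaev \cite{KA} in the case $x=1/N$.

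The second ingredient, which we believe to be new, is that these measures converge at every irrational (Proposition \ref{unique}). Any limit point transforms under an irrational rotation with the weight $4\sin^2(\pi u)$, and we show that only one probability measure does so. For strictly positive weights, such measures were studied by Douady and Yoccoz \cite{DY}, who proved uniqueness and continuous dependence results, and by Conze and Guivarc'h \cite{CG}. Our weight has a zero, and we argue directly with a three-term recurrence for the Fourier coefficients. At roots of unity, an inhomogeneous version of this recurrence is known for the so-called descendants of the Kashaev invariant; see Garoufalidis and Zagier \cite{GZ} and Garoufalidis and Kashaev \cite{GK}.

None of the results just mentioned is assumed below, and we use only textbook analysis. Since the argument relies on compactness, it gives no rate of convergence. In particular, we do not reprove the explicit oscillation bound from which Theorem 1 of \cite{AB} is deduced in that paper.

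The integral formula also controls the size of $h$. In \cite[Theorem 3]{AB} it was shown that $h(x)=\V/(2\pi x)+O(1+|\log x|)$ on $(0,1)\cap\mathbb{Q}$. We obtain the following sharper result, whose first part was conjectured there.

\begin{thm}\label{asymp}
The function
\[
\psi(x)=h(x)-\frac{\V}{2\pi x}+\frac32\log x
\]
is bounded on $(0,1)\cap\mathbb{Q}$, and $\psi(x)\to-\frac14\log 3$ as $x\to0^+$ along the rationals.
\end{thm}

Theorems \ref{main} and \ref{asymp} verify, for the knot $4_1$, both hypotheses of the conditional limit theorem of Bettin and Drappeau \cite[Theorem 4]{BD}. The stable limit law for $\log\J$, first established in \cite{AB}, therefore also follows from that theorem as it stands.

Section \ref{prelim} introduces the objects we work with and explains the idea of the proof. The two ingredients are proved in Sections \ref{factor_sec} and \ref{unique_sec}. We deduce Theorem \ref{main} in Section \ref{cont_sec}, and Theorem \ref{asymp} in Section \ref{asy_sec}.

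\section{Trigonometric products and the double sine function}\label{prelim}

We write $\T=\mathbb{R}/\mathbb{Z}$ and $e(u)=e^{2\pi iu}$, and let $\{u\}\in[0,1)$ be the fractional part of $u$. The unit mass at $u\in\T$ is $\delta_u$, and $\mu[u]$ denotes the mass which a measure $\mu$ gives to the point $u$. Finally,
\[
w(u):=4\sin^2(\pi u)=2-e(u)-e(-u).
\]

\subsection{Sudler products as measures}

The Sudler products are $P_n(x):=\prod_{j=1}^n|2\sin(\pi jx)|$, with $P_0(x)=1$. If $r$ is a reduced rational with denominator $q\ge1$, then $P_n(r)=0$ for $n\ge q$, and $P_{q-1}(r)=\prod_{j=1}^{q-1}|1-e(j/q)|=q$. Hence
\begin{equation}\label{Jlarge}
\J(r)=\sum_{n=0}^{q-1}P_n(r)^2\ge q^2 .
\end{equation}
We attach to $r$ the probability measure
\[
\mu_r:=\frac{1}{\J(r)}\sum_{n=0}^{q-1}P_n(r)^2\,\delta_{nr}
\]
on $\T$. Since $P_n(r)^2\,w((n+1)r)=P_{n+1}(r)^2$ and $P_q(r)=0$, a shift of the summation index gives
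\begin{equation}\label{almost}
\int f\dd\mu_r=\int w(u+r)f(u+r)\dd\mu_r(u)+\frac{f(0)}{\J(r)}
\end{equation}
for every function $f$ on $\T$.

\subsection{The double sine function}

We start from the classical integral
\begin{equation}\label{logsine}
\int_0^\infty\left(\frac1t-\frac{\cosh((1-2z)t)}{\sinh t}\right)\frac{\mathrm{d}t}{t}=\log(2\sin(\pi z)), \qquad 0<z<1 .
\end{equation}
To check it at $z=1/2$, insert the alternating partial fraction expansion
\begin{equation}\label{partial}
\frac1t-\frac1{\sinh t}=2t\sum_{k=1}^\infty\frac{(-1)^{k-1}}{t^2+\pi^2k^2}
\end{equation}
and integrate term by term, which gives $\sum_{k\ge1}(-1)^{k-1}/k=\log2$. The derivatives of the two sides of \eqref{logsine} agree as well, since expanding $1/\sinh t$ in a geometric series gives
\begin{equation}\label{cot}
2\int_0^\infty\frac{\sinh((1-2z)t)}{\sinh t}\dd t=\sum_{k=0}^\infty\left(\frac1{k+z}-\frac1{k+1-z}\right)=\pi\cot(\pi z).
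\end{equation}

For $x>0$ and $0<z<1+x$, define $G_x(z)>0$ by
\begin{equation}\label{Gdef}
\log G_x(z):=\int_0^\infty\left(\frac{\sinh((1+x-2z)t)}{2\sinh(t)\sinh(xt)}-\frac{1+x-2z}{2xt}\right)\frac{\mathrm{d}t}{t}.
\end{equation}
This is the reciprocal of the double sine function with periods $1$ and $x$. We need only its most basic properties, and recall how they are proved.

\begin{lem}\label{Glemma}
The function $G_x(z)$ is jointly continuous in $(x,z)$, and
\begin{align}
G_x(z+x)&=2\sin(\pi z)\,G_x(z) && (0<z<1), \label{shiftx}\\
G_x(z+1)&=2\sin(\pi z/x)\,G_x(z) && (0<z<x). \label{shift1}
\end{align}
\end{lem}

\begin{proof}
Locally uniformly in $(x,z)$, the bracket in \eqref{Gdef} is $O(t)$ as $t\to0$, and is $O(1/t)$ as $t\to\infty$ because $|1+x-2z|<1+x$. So the integral converges, and it is continuous by dominated convergence. The identity
\[
\sinh((1-x-2z)t)-\sinh((1+x-2z)t)=-2\cosh((1-2z)t)\sinh(xt)
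\]
shows that $\log G_x(z+x)-\log G_x(z)$ is the integral in \eqref{logsine}. This proves \eqref{shiftx}. Replacing $t$ by $t/x$ in \eqref{Gdef} gives $G_x(z)=G_{1/x}(z/x)$, so \eqref{shift1} follows from \eqref{shiftx} for $G_{1/x}$.
\end{proof}

\subsection{The idea of the proof}

By \eqref{shiftx}, each step $z\mapsto z+x$ multiplies $G_x$ by one factor of a Sudler product at $x$. By \eqref{shift1}, each reduction $z\mapsto z-1$ divides it by one factor of a Sudler product at $1/x$. Following the orbit of the rotation by $x$, we thus express every term of $\J(x)$ as a term of $\J(1/x)$ times a factor which depends only on $x$ and on the current position. So $\J(x)/\J(1/x)$ is an average of a well-behaved function, and all the arithmetic is carried by the averaging measure, which is $\mu_{-1/x}$. We never need to know where this measure is concentrated. Near an irrational the last term in \eqref{almost} disappears, and the equation which is left has only one solution.

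\section{Exact factorization of $\J$}\label{factor_sec}

For $0<x\le1$, $u\ge0$ and $0\le v\le1$, put
\[
W_x(u):=\begin{cases} G_x(u+x)^2/G_x(x)^2 & \text{if } u<1,\\ 0 & \text{if } u\ge1,\end{cases}
\qquad\quad
F_x(v):=\sum_{j=0}^\infty W_x(x(j+v)).
\]

\begin{prop}\label{factor}
The function $F_x(v)$ is jointly continuous on $(0,1]\times[0,1]$, and is positive whenever $xv<1$. For every rational $x\in(0,1)$,
\begin{equation}\label{formula}
e^{h(x)}=\int_{\T}F_x(\{u\})\dd\mu_{-1/x}(u).
\end{equation}
\end{prop}

We first factorize the individual terms of $\J(x)$.

\begin{lem}\label{recip}
Let $x=p/q\in(0,1)$ be a reduced rational, and let $0\le n<q$. Then
\[
P_n(x)=P_{\lfloor nx\rfloor}(1/x)\,\frac{G_x(\{nx\}+x)}{G_x(x)} .
\]
\end{lem}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Let $1\le n<q$, and write $nx=m+u$ with $m\in\mathbb{Z}$ and $0<u<1$. We claim that
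\begin{equation}\label{step}
P_{n-1}(x)=P_m(1/x)\,\frac{G_x(u)}{G_x(x)} .
\end{equation}
If $u\ge x$, this is the induction hypothesis. If $u<x$, the induction hypothesis reads $P_{n-1}(x)=P_{m-1}(1/x)\,G_x(u+1)/G_x(x)$. Since $u/x=n-m/x$, formula \eqref{shift1} gives $G_x(u+1)=|2\sin(\pi m/x)|\,G_x(u)$, and \eqref{step} holds again. Now multiply \eqref{step} by $|2\sin(\pi nx)|=2\sin(\pi u)$ and apply \eqref{shiftx}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{factor}]
By Lemma \ref{Glemma}, $W_x(u)$ is jointly continuous at all points with $u\ne1$. For $0<u<1$ we have $W_x(u)=w(u)\,G_x(u)^2/G_x(x)^2$ by \eqref{shiftx}. As $w(1)=0$ and $G$ is continuous at the points $(x,1)$, the function $W_x(u)$ is jointly continuous at $u=1$ as well. Only indices $j<1/x$ contribute to $F_x(v)$, so $F_x(v)$ is jointly continuous. If $xv<1$, then $F_x(v)\ge W_x(xv)>0$.

Let $x=p/q$ be reduced. We group the integers $0\le n<q$ according to the value $m=\lfloor nx\rfloor$, which runs from $0$ to $p-1$. The integers $n\ge m/x$ are the numbers $n=m/x+j+\{-m/x\}$ with $j=0,1,2,\dots$, and for these
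\[
nx-m=x(j+\{-m/x\}).
\]
We have $\lfloor nx\rfloor=m$ exactly when this number is less than $1$; otherwise $W_x$ vanishes at it. Lemma \ref{recip} therefore yields
\[
\J(x)=\sum_{n=0}^{q-1}P_{\lfloor nx\rfloor}(1/x)^2\,W_x(\{nx\})=\sum_{m=0}^{p-1}P_m(1/x)^2\,F_x(\{-m/x\}).
\]
The functions $P_m$ and $\J$ are even, and $-1/x$ has denominator $p$. Dividing by $\J(1/x)$ thus gives \eqref{formula}.
\end{proof}

\section{A uniqueness principle}\label{unique_sec}

\begin{prop}\label{unique}
Let $\beta$ be irrational. There is exactly one Borel probability measure $\mu=\mu_\beta$ on $\T$ such that
\begin{equation}\label{quasi}
\int f\dd\mu=\int w(u+\beta)f(u+\beta)\dd\mu(u) \qquad\text{for all } f\in C(\T).
\end{equation}
It satisfies $\mu_\beta[0]=0$, and $\mu_r\to\mu_\beta$ weakly as $r\to\beta$ along the rationals.
\end{prop}

\begin{proof}
Let $r_i\to\beta$ be rationals. Their denominators tend to infinity, so $\J(r_i)\to\infty$ by \eqref{Jlarge}. Since $\T$ is compact, $(\mu_{r_i})$ has a subsequence which converges weakly to a probability measure. By \eqref{almost} and the uniform continuity of $wf$, every such limit satisfies \eqref{quasi}. This proves existence, and shows that the convergence $\mu_r\to\mu_\beta$ will follow from uniqueness. So let $\mu$ and $\nu$ be two probability measures satisfying \eqref{quasi}.

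\medskip
\noindent\textbf{Atoms.} Equation \eqref{quasi} says that two finite Borel measures are equal, so it remains true when $f$ is the indicator of a point. Thus
\[
\mu[u]=w(u)\,\mu[u-\beta] \qquad (u\in\T),
\]
and likewise for $\nu$. In particular $\mu[0]=0$. Since $w$ is even, the function $B(u):=\mu[u]\,\nu[-u-\beta]$ satisfies
\[
B(u)=w(u)\,\mu[u-\beta]\,\nu[-u-\beta]=\mu[u-\beta]\,\nu[-u]=B(u-\beta).
\]
The points $u+k\beta$, $k\in\mathbb{Z}$, are distinct, so $\sum_kB(u+k\beta)\le\sum_k\mu[u+k\beta]\le1$. All terms of the first sum are equal, hence $B=0$. As $w$ vanishes only at $0$, we conclude that
\begin{equation}\label{atoms}
\mu[u-\beta]\,\nu[-u-\beta]=0 \qquad\text{for all } u\in\T\setminus\{0\}.
\end{equation}

\medskip
\noindent\textbf{Fourier coefficients.} Let $X$ and $Y$ be independent $\T$-valued random variables such that $X-\beta$ has law $\mu$ and $Y-\beta$ has law $\nu$. For $k\in\mathbb{Z}$ put $c_k=\mathbb{E}\,e(kX)$ and $d_k=\mathbb{E}\,e(kY)$. With $f(u)=e(ku)$, equation \eqref{quasi} becomes $e(-k\beta)c_k=2c_k-c_{k+1}-c_{k-1}$, that is,
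\begin{equation}\label{rec}
c_{k+1}+c_{k-1}=(2-e(-k\beta))\,c_k .
\end{equation}
The sequence $(d_k)$ obeys the same recurrence. Consequently the Wronskian
\[
D:=c_kd_{k+1}-c_{k+1}d_k=\mathbb{E}\Big(e(k(X+Y))\,\big(e(Y)-e(X)\big)\Big)
\]
does not depend on $k$. As in the proof of Wiener's lemma, we average over $0\le k<K$ and let $K\to\infty$. The averages of $e(k(X+Y))$ converge boundedly to the indicator of the event $X+Y=0$. By dominated convergence and independence,
\[
D=\sum_{u\in\T}\mu[u-\beta]\,\nu[-u-\beta]\,\big(e(-u)-e(u)\big).
\]
The terms with $u\ne0$ vanish by \eqref{atoms}, and the term $u=0$ vanishes because of its last factor. Hence $D=0$. Taking $k=0$ and using $c_0=d_0=1$, we get $c_1=d_1$. Now \eqref{rec} gives $c_k=d_k$ for all $k\in\mathbb{Z}$. So $X$ and $Y$ have the same law, and $\mu=\nu$.
\end{proof}

\section{Zagier's function $h(x)$}

\subsection{Continuity}\label{cont_sec}

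\begin{proof}[Proof of Theorem \ref{main}]
Since $h(-x)=h(x)$ and $h(1/x)=-h(x)$, we may assume that $0<\alpha<1$. Put $\beta=-1/\alpha$, and let $x\to\alpha$ along the rationals. By Proposition \ref{factor} we have $F_x\to F_\alpha$ uniformly on $[0,1]$, and therefore
\[
e^{h(x)}=\int_\T F_\alpha(\{u\})\dd\mu_{-1/x}(u)+o(1).
\]
The integrand is bounded, and is continuous on $\T\setminus\{0\}$. By Proposition \ref{unique}, the measures $\mu_{-1/x}$ converge weakly to $\mu_\beta$, which has no atom at $0$. Hence the integral tends to $\int F_\alpha(\{u\})\dd\mu_\beta(u)$. This number is finite and positive, because $F_\alpha$ is continuous and positive on $[0,1]$. Thus
\[
\lim_{x\to\alpha}h(x)=\log\int_\T F_\alpha(\{u\})\dd\mu_{-1/\alpha}(u)\in\mathbb{R}. \qedhere
\]
\end{proof}

\subsection{Asymptotics}\label{asy_sec}

\begin{proof}[Proof of Theorem \ref{asymp}]
We first show that $h$ is bounded on $[\eta,1)\cap\mathbb{Q}$ for each $\eta\in(0,1)$. An upper bound is immediate from Proposition \ref{factor}. For a lower bound, let $f$ be the indicator of the arc $(9/10,1)$. Then $f(0)=0$ and $wf\le w(1/10)<1/2$, so by \eqref{almost} every $\mu_r$ gives this arc mass at most $1/2$. By \eqref{formula}, $e^{h(x)}$ is then at least half the minimum of $F$ on $[\eta,1]\times[0,9/10]$, which is positive.

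In view of \eqref{formula}, it remains to prove that
\begin{equation}\label{Fasymp}
F_x(v)=(1+o(1))\,3^{-1/4}x^{-3/2}\exp\left(\frac{\V}{2\pi x}\right) \qquad (x\to0^+)
\end{equation}
uniformly in $v\in[0,1]$. All estimates below are uniform in $v$.

Dividing \eqref{shiftx} by \eqref{shift1} and letting $z\to0^+$ gives $G_x(x)/G_x(1)=x$, while \eqref{Gdef} shows that $G_x(x)G_x(1)=1$. Hence $G_x(x)^2=x$. Next, let
\[
\Lambda(s):=\int_0^s\log(2\sin(\pi z))\dd z, \qquad 0\le s\le1,
\]
so that $\Lambda(0)=\Lambda(1/2)=\Lambda(1)=0$. Integrating \eqref{logsine} from $1/2$ to $s\in(0,1)$, we find
\[
\Lambda(s)=\int_0^\infty\left(\frac{\sinh((1-2s)t)}{2t\sinh t}-\frac{1-2s}{2t}\right)\frac{\mathrm{d}t}{t}.
\]
A comparison with \eqref{Gdef} gives $\log G_x(s+x/2)=\Lambda(s)/x-E_x(s)$, where
\[
E_x(s)=\int_0^\infty\frac{\sinh((1-2s)t)}{2\sinh t}\left(\frac1{xt}-\frac1{\sinh(xt)}\right)\frac{\mathrm{d}t}{t}.
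\]
By \eqref{partial}, the bracket lies between $0$ and $xt$, so $|E_x(s)|\le x|\cot(\pi s)|$ by \eqref{cot}. The factor in front of the bracket has absolute value at most $1/2$, so also $|E_x(s)|\le\frac12\log2$, by \eqref{logsine} with $z=1/2$.

Put $s_j=x(j+v+1/2)$ for $j\ge0$. If $s_j<1$, then the $j$-th term of $F_x(v)$ is
\begin{equation}\label{term}
W_x(x(j+v))=\frac1x\exp\left(\frac{2\Lambda(s_j)}{x}-2E_x(s_j)\right).
\end{equation}
There is at most one further nonzero term, of the form $W_x(u)$ with $1-x/2\le u<1$. It is negligible, since $W_x(u)\le4G_x(u)^2/x=e^{o(1/x)}$ by \eqref{shiftx} and $\Lambda(1)=0$.

We finish with Laplace's method. The function $\Lambda$ attains its maximum only at $5/6$, where $2\Lambda(5/6)=\V/(2\pi)$ by \eqref{vol}, and $\Lambda''(5/6)=-\pi\sqrt3$. Hence each of the $O(1/x)$ terms \eqref{term} with $|s_j-5/6|>x^{2/5}$ is
\[
\ll\frac1x\exp\left(\frac{\V}{2\pi x}-cx^{-1/5}\right)
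\]
with a constant $c>0$, and these terms are negligible too. In the remaining terms write $s_j=5/6+y_j\sqrt x$. By Taylor's formula their sum is
\[
\frac{1+O(x^{1/5})}{x}\exp\left(\frac{\V}{2\pi x}\right)\sum_{|y_j|\le x^{-1/10}}e^{-\pi\sqrt3\,y_j^2}.
\]
The points $y_j$ have spacing $\sqrt x$, so the last sum is asymptotic to
\[
x^{-1/2}\int_{-\infty}^{\infty}e^{-\pi\sqrt3\,y^2}\dd y=3^{-1/4}x^{-1/2}.
\]
This proves \eqref{Fasymp}, and with it the theorem.
\end{proof}

\end{document}
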